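\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\deq}{d_{\mathrm{eq}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\AS}{AS}
\DeclareMathOperator{\Imag}{Im}

\begin{document}

\title{Higher orbital integrals for discrete subgroups of Lie groups}
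\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Song and Tang's higher orbital integrals are cyclic cocycles on the Schwartz algebra of a linear reductive Lie group $G$. We construct cocycles that play this role for every discrete subgroup $\Gamma<G$, including groups such as $\SL(3,\Z)$ that do not have the rapid decay property. Take a cyclic cocycle on $\C\Gamma$ of at most exponential growth, supported on the conjugacy class of an element of finite order. We show that for every $\delta>0$, its periodic class contains a cocycle of degree $O(1+1/\delta)$ that is continuous on the algebra of elements of $C^*_r(\Gamma)$ with exponential decay rate $\delta$. The order $1/\delta$ is optimal. The resulting pairings are defined on all of $K_0(C^*_r(\Gamma))$ and satisfy a fixed point formula, and the associated higher delocalised eta invariants converge for arbitrarily small spectral gaps.
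\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let a group act properly and cocompactly on a manifold, and let $D$ be an invariant elliptic operator. The index of $D$ lies in the $K$-theory of the reduced $C^*$-algebra of the group, and cyclic cocycles turn it into numbers. This involves two separate problems. The first is to compute the pairing, which can be done with kernels of finite propagation. The second is to show that the cocycle converges on a subalgebra large enough to carry the $K$-theory of the $C^*$-algebra. The second problem also arises for secondary invariants, because these involve heat operators for arbitrarily large times.

For a connected, linear reductive Lie group $G$, both problems have been solved. Song and Tang \cite{ST} proved that their higher orbital integrals converge on Harish-Chandra's Schwartz algebra. Hochs, Song and Tang \cite{HST} computed the pairings, and showed that these determine the index.

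The model for that work was the higher index theorem of Connes and Moscovici for discrete groups \cite{CM90}. For a discrete subgroup $\Gamma<G$, however, the second problem has remained open in general. Connes and Moscovici solved it at the identity element, for cocycles of polynomial growth on groups with the rapid decay property. This property fails for $\SL(d,\Z)$ if $d\geq 3$; see \cite{Chatterji}. At other conjugacy classes, the problem was solved for hyperbolic groups \cite{CWXY,PSZ,Pu10} and for groups of polynomial growth \cite{John,PSZ}. For general groups, Chen, Wang, Xie and Yu \cite{CWXY} showed that higher delocalised eta invariants, which go back to Lott \cite{Lott}, converge for cocycles of exponential growth if the spectral gap is \emph{sufficiently large}. The survey \cite{XY} singles out the extension of cocycles as the main remaining difficulty in this approach.

Our main result, Theorem \ref{thm ext}, solves the extension problem in periodic cyclic cohomology for all discrete subgroups of $G$; see Table \ref{table results}. More generally, it applies to groups acting properly on complete, simply connected manifolds of bounded nonpositive curvature. We use the Banach algebras $\cA_\delta\subset C^*_r(\Gamma)$ of elements that can be approximated in norm, at the exponential rate $\delta$, by finitely supported functions. Their union over $\delta>0$ has the same $K$-theory as $C^*_r(\Gamma)$. A cocycle that is continuous on some $\cA_\delta$ has at most exponential growth. We prove that this necessary condition is sufficient for its class to extend to \emph{every} $\cA_\delta$, provided that the degree is allowed to grow like $1/\delta$.

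The growth of the degree cannot be avoided. Theorem \ref{thm sharp} gives a subgroup of $\SL(3,\Z)$ and a class for which the order $1/\delta$ is optimal. This class does not extend, in any degree, to any Fr\'echet subalgebra closed under holomorphic functional calculus. So for general discrete subgroups of $G$, no single algebra can take the place of the Schwartz algebra.

\begin{table}
\centering
\small
\begin{tabular}{|l|l|l|}
\hline
& identity element & other conjugacy classes\\
\hline
reductive Lie groups $G$ & Piazza--Posthuma \cite{PP} & Song--Tang \cite{ST}\\
\hline
hyperbolic groups & Connes--Moscovici \cite{CM90} &
\begin{tabular}{@{}l@{}} Puschnigg \cite{Pu10}\\ Chen--Wang--Xie--Yu \cite{CWXY}\\ Piazza--Schick--Zenobi \cite{PSZ}\end{tabular}\\
\hline
discrete subgroups of $G$ & Theorem \ref{thm ext} & Theorem \ref{thm ext}\\
\hline
\end{tabular}
\caption{Extension of cyclic cocycles beyond compactly supported functions}
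\label{table results}
\end{table}

Theorem \ref{thm ext} has the following consequences.
\begin{itemize}
\item The extended cocycles pair with all of $K_0(C^*_r(\Gamma))$, and their values on indices are given by a fixed point formula (Theorem \ref{thm index}). For cocompact lattices, they determine every class in $K_0(C^*_r(\Gamma))$ up to torsion (Corollary \ref{cor detect}).
\item Their higher delocalised eta invariants converge for every invertible Dirac operator, however small its spectral gap (Theorem \ref{thm eta}). A large degree takes the place of the large gap in \cite{CWXY}.
\end{itemize}

These results do not give new cases of the Novikov or Baum--Connes conjectures. For the groups considered here, functionals on $K$-theory that detect indices were already available from the work of Kasparov \cite{Kasparov} and of Connes, Gromov and Moscovici \cite{CGM}. The dual Dirac operator also gives cocycles with infinitely many components \cite[Section IV.9]{Connes}. What is new is the existence of convergent cocycles of finite degree. For higher rank lattices, the usual source of such cocycles, finitely summable Fredholm modules, is ruled out by a theorem of Puschnigg \cite{Pu11}.

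The proof views a cyclic chain as a loop in the symmetric space. Localisation for the action that rotates loops lets us replace a cocycle by one supported on loops whose first $N$ Fourier coefficients are small. Such a loop is about $N$ times as long as its distance to its own centre. For large $N$, the weak decay along the loop then outweighs the volume growth.

\section{An extension theorem and an index theorem}

Let $Y$ be a complete, simply connected Riemannian manifold with sectional curvatures in $[-\kappa^2,0]$. Let $\Gamma$ be a countable group acting properly and isometrically on $Y$. The main example is a discrete subgroup of $G$ acting on $Y=G/K$, for a maximal compact subgroup $K<G$. Fix $o\in Y$, and write $|g|:=d(o,go)$. By volume comparison and properness, there are $C,h>0$ such that for all $v\in Y$ and $R\geq 0$,
\begin{equation}\label{eq growth}
\vol B(v,R)\leq Ce^{hR},\qquad \#\{g\in\Gamma;\ |g|\leq R\}\leq Ce^{hR}.
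\end{equation}
We may replace $Y$ by $Y\times Y$, with the metric rescaled so that $|g|$ is unchanged. So we assume that $n:=\dim Y$ is even and that $\Gamma$ preserves an orientation of $Y$.

\subsection{Algebras and cocycles}

Let $\C\Gamma_R$ be the space of functions on $\Gamma$ supported where $|g|\leq R$, and let $\|\cdot\|$ be the norm of $C^*_r(\Gamma)$. For $\delta>0$, let $\cA_\delta\subset C^*_r(\Gamma)$ be the set of sums
\[
a=\sum_{R=0}^\infty a_R,\qquad a_R\in\C\Gamma_R,\qquad \sum_{R=0}^\infty e^{\delta R}\|a_R\|<\infty.
\]
Let $\|a\|_\delta$ be the infimum of the last sum over all such decompositions. Then $\cA_\delta$ is a quotient of a weighted $\ell^1$-sum, and it is a unital Banach algebra in which $\C\Gamma$ is dense. We will see in Lemma \ref{lem hol} that
\begin{equation}\label{eq K}
K_0(C^*_r(\Gamma))=\varinjlim_{\delta\downarrow0}K_0(\cA_\delta).
\end{equation}

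A cochain of degree $m$ on $\C\Gamma$ is a function $\varphi$ on $\Gamma^{m+1}$. It is \emph{supported on the conjugacy class of} $\gamma\in\Gamma$ if $\varphi(g_0,\ldots,g_m)=0$ unless $g_0\cdots g_m$ is conjugate to $\gamma$. It has \emph{at most exponential growth} if for some $C>0$,
\[
|\varphi(g_0,\ldots,g_m)|\leq Ce^{C(|g_0|+\cdots+|g_m|)}.
\]
Periodic cyclic cohomology $HP^*$ is computed by the $(b,B)$-complex of cochains with finitely many nonzero components. A cyclic cocycle is a $(b,B)$-cocycle with one component. On Banach algebras, we use continuous cochains.

\begin{theorem}[Extension theorem]\label{thm ext}
Let $\gamma\in\Gamma$ have finite order, and let $\varphi$ be a cyclic cocycle on $\C\Gamma$ supported on the conjugacy class of $\gamma$. Suppose that $\varphi$ has at most exponential growth, or that $\Gamma\backslash Y$ is compact. Then there are a constant $C$ and, for every $\delta>0$, a continuous cyclic cocycle $\Phi_\delta$ on $\cA_\delta$, with the following properties.
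\begin{enumerate}
\item[(a)] The cocycle $\Phi_\delta$ is supported on the conjugacy class of $\gamma$, and its degree is at most $C(1+1/\delta)$.
\item[(b)] The restriction of $\Phi_\delta$ to $\C\Gamma$ has the same class in $HP^*(\C\Gamma)$ as $\varphi$.
\item[(c)] If $\delta'<\delta$, then the restriction of $\Phi_{\delta'}$ to $\cA_\delta$ has the same class in $HP^*(\cA_\delta)$ as $\Phi_\delta$.
\end{enumerate}
\end{theorem}

For discrete subgroups of $G$, nothing is lost by assuming that $\gamma$ has finite order. The periodic cyclic cohomology supported on any other conjugacy class is then zero \cite{Burghelea,Eckmann}.

From now on, $\gamma$ has finite order $r$, and $Z$ is its centraliser in $\Gamma$. We extend every tuple $x=(x_0,\ldots,x_m)\in\Gamma^{m+1}$ to a sequence indexed by $\Z$, via $x_{i+m+1}:=\gamma x_i$. The formula $g_i=x_{i-1}^{-1}x_i$ defines a bijection from $Z\backslash\Gamma^{m+1}$ onto the set of tuples $(g_0,\ldots,g_m)$ whose product is conjugate to $\gamma$. So we may view a cochain supported on this conjugacy class as a $Z$-invariant function of $x$, with
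\begin{equation}\label{eq cochain}
\varphi(a_0,\ldots,a_m)=\sum_{x\in Z\backslash\Gamma^{m+1}}\varphi(x)\prod_{i=0}^m a_i(x_{i-1}^{-1}x_i)
\end{equation}
for $a_i\in\C\Gamma$. The \emph{length} of $x$ is $L(x):=\sum_{i=0}^m d(x_{i-1}o,x_io)=\sum_{i=0}^m|g_i|$.

A \emph{$\gamma$-cocycle} of degree $k$ is a $Z$-invariant function $c$ on $\Gamma^{k+1}$ that is alternating, is invariant under left multiplication by $\gamma$ in each variable separately, and satisfies
\[
\sum_{i=0}^{k+1}(-1)^ic(x_0,\ldots,\hat x_i,\ldots,x_{k+1})=0.
\]
These cocycles compute $H^k(Z;\C)$. Via \eqref{eq cochain}, such a function defines a cyclic cocycle $\tau_c$. If $k=0$ and $c=1$, then $\tau_c$ is the orbital integral at $\gamma$. If $\gamma=e$, then $\tau_c$ is the cocycle used in \cite{CM90}.

\begin{theorem}[The degree bound is optimal]\label{thm sharp}
Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, and let $\Gamma=\Z^2\rtimes_A\Z<\SL(3,\Z)$ act on $\SL(3,\R)/\SO(3)$. Let $\gamma=e$. Using the affine action by $\Gamma$ on $\R^2$, let $c(x_0,x_1,x_2)$ be the signed area of the triangle with vertices $x_i\cdot 0$. Then $\tau_c$ has at most exponential growth, and the following statements hold.
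\begin{enumerate}
\item[(a)] There is an $\varepsilon>0$ such that for all $\delta>0$, every continuous cyclic cocycle on $\cA_\delta$ that restricts to the periodic class of $\tau_c$ has degree at least $\varepsilon/\delta-1$.
\item[(b)] Let $\cB\supset\C\Gamma$ be a Fr\'echet algebra, continuously included in $C^*_r(\Gamma)$ and closed under holomorphic functional calculus. Then no continuous cyclic cocycle on $\cB$ restricts to the periodic class of $\tau_c$.
\end{enumerate}
\end{theorem}

\subsection{An index pairing}

Suppose that $\varphi$ in Theorem \ref{thm ext} has even degree. By part (c) and \eqref{eq K}, the cocycles $\Phi_\delta$ together define a homomorphism
\[
\langle\Phi,-\rangle\colon K_0(C^*_r(\Gamma))\to\C.
\]

Let $X$ be an even-dimensional manifold on which $\Gamma$ acts properly and cocompactly, and let $D$ be an equivariant twisted $\mathrm{Spin}^c$-Dirac operator on $X$. Let $\cL^1$ be the algebra of trace class operators. A parametrix of finite propagation defines a class $\ind^{\mathrm{alg}}(D)\in K_0(\C\Gamma\otimes\cL^1)$, whose image in $K_0(C^*_r(\Gamma))$ is $\ind_\Gamma(D)$.

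Let $(f_x)_{x\in\Gamma}$ be a smooth, locally finite partition of unity on $X$ such that $f_{gx}(gp)=f_x(p)$. A $\gamma$-cocycle $c$ defines the closed, $Z$-invariant form
\begin{equation}\label{eq omega}
\omega_c:=\sum_{x_0,\ldots,x_k\in\Gamma}c(x_0,\ldots,x_k)\,f_{x_0}\,df_{x_1}\wedge\cdots\wedge df_{x_k}.
\end{equation}
Let $\AS_\gamma(D)$ be the Atiyah--Segal--Singer integrand on the fixed point set $X^\gamma$. Let $\chi_\gamma\in C_c^\infty(X^\gamma)$ be a function whose translates by $Z$ add up to $1$. For even $k$, the algebraic index is known to satisfy
\begin{equation}\label{eq alg index}
\langle\tau_c\#\Tr,\ind^{\mathrm{alg}}(D)\rangle=C_k\int_{X^\gamma}\chi_\gamma\,\omega_c\wedge\AS_\gamma(D),
\end{equation}
for a universal constant $C_k\neq0$. See \cite[Theorem 5.4]{CM90} for free actions, \cite{WW} for $k=0$, and \cite{PPT,PPST} for the general case. We use \eqref{eq alg index} only in the second half of the next theorem and in Corollary \ref{cor detect}.

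\begin{theorem}[Index theorem]\label{thm index}
If $\varphi$ is as in Theorem \ref{thm ext} and has even degree, then
\[
\langle\Phi,\ind_\Gamma(D)\rangle=\langle\varphi\#\Tr,\ind^{\mathrm{alg}}(D)\rangle.
\]
In particular, if $\varphi=\tau_c$, then
\begin{equation}\label{eq index}
\langle\Phi,\ind_\Gamma(D)\rangle=C_k\int_{X^\gamma}\chi_\gamma\,\omega_c\wedge\AS_\gamma(D).
\end{equation}
\end{theorem}

\subsection{Idea of the proof and relation with loop spaces}

Without rapid decay, one cannot take absolute values inside the sum \eqref{eq cochain}. The sums that operator norms do control are those weighted by a product $\prod_iF_i(x_i)$ of functions of one variable. Such a sum is the trace of a product of convolution and multiplication operators. It is bounded by the product of their norms, times the number of elements in the support of any one $F_i$.

We write our cocycles as integrals over a point $v\in Y$, an approximate centre of mass of the points $x_io$. For fixed $v$, Fourier inversion expresses the integrand in terms of products as above. The difficulty is that $v$ may lie at a distance comparable to $L(x)$ from all the points $x_io$. The supports then have about $e^{hL(x)}$ elements, while membership of $\cA_\delta$ only supplies a factor $e^{-\delta L(x)}$.

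We therefore multiply the integrand by a form $\Theta_N$ that is cohomologous to $1$, and that forces the first $N$ Fourier coefficients of the loop through the points $x_io$ to be small. On its support, one of these points lies within about $rL(x)/N$ of $v$. The loss is then $e^{CL(x)/N}$, which is harmless once $N>C/\delta$.

The relation between Connes' operator $B$ and rotation of loops is classical \cite{GJP,Jones}, as is the use of localisation on loop spaces in index theory \cite{Atiyah}. Forms like $\Theta_N$ are a standard tool in equivariant localisation; see \cite[Chapter 7]{BGV} and \cite{Paradan}. The new step is to use them to obtain an estimate in terms of operator norms.

\section{Cocycles from loops}

In this section we construct the cocycles on $\C\Gamma$ and identify their classes. Their continuity is proved in Section \ref{sec cont}.

\subsection{Reduction to differential forms}

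In terms of the tuples $x$, face maps delete an entry, degeneracies repeat an entry, and the cyclic operator maps $x$ to $(x_{-1},\ldots,x_{m-1})$. A cochain is normalised if it vanishes whenever $x_i=x_{i+1}$ for some $0\leq i<m$. For a normalised cochain $\varphi$ of degree $m+1$,
\begin{equation}\label{eq B}
(B\varphi)(x_0,\ldots,x_m)=\sum_{i=1}^{m+1}(-1)^{mi}\varphi(x_{i-1},x_i,\ldots,x_{i+m}).
\end{equation}
The next lemma is Burghelea's computation \cite{Burghelea}, with control on growth added.

\begin{lemma}\label{lem Burghelea}
Every cyclic cocycle $\varphi$ supported on the conjugacy class of $\gamma$ has the same periodic class as a finite sum of cocycles $\tau_c$, of degrees with the same parity as that of $\varphi$. If $\varphi$ has at most exponential growth, then so do these cocycles.
\end{lemma}
\begin{proof}
Let $H$ be the group generated by $\gamma$. For a nonempty countable set $S$ with a free action by $H$, let $C_m(S)$ be the space of coinvariants of $\C[S^{m+1}]$ for the diagonal action. The operators above make this a cyclic vector space. Let $\Lambda_m(S):=\bigwedge^{m+1}\C[H\backslash S]$, with the simplicial boundary $\partial$. The projection
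\[
\pi\colon(C_*(S),b,B)\to(\Lambda_*(S),\partial,0)
\]
is a map of mixed complexes, because every tuple that occurs in the image of $B$ has two entries in the same $H$-orbit. The complexes $(C_*(S),b)$ and $(\Lambda_*(S),\partial)$ both have the homology of a point, since taking coinvariants is exact. So $\pi$ induces a quasi-isomorphism of the total complexes that compute cyclic homology.

As functors of $S$, the terms of these total complexes are direct summands of finite sums of the functors $S\mapsto\C[S^p]$. The latter are linearisations of representable functors, and hence projective. So $\pi$ has a natural homotopy inverse $\pi'$ on total complexes, with natural homotopies. Take $S=\Gamma$. By naturality, all these maps commute with the action by $Z$. Therefore $\varphi$ is cohomologous to $\varphi\circ\pi'\circ\pi$, which is a finite sum of cocycles $\tau_c$.

By the Yoneda lemma, the components of $\pi'\circ\pi$ are finite linear combinations of maps of the form $x\mapsto(\gamma^{a_0}x_{i_0},\ldots,\gamma^{a_p}x_{i_p})$. The length of the latter tuple is at most $(p+1)rL(x)$, so exponential growth is preserved.
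\end{proof}

Fix a $\gamma$-cocycle $c$ of degree $k$. We assume that $\tau_c$ has at most exponential growth, or that $\Gamma\backslash Y$ is compact. Write
\[
Y_\gamma:=\{v\in Y;\ d(v,\gamma v)\leq2\},\qquad\rho(v):=d(v,\Gamma o).
\]

\begin{lemma}\label{lem omega}
There are an equivariant partition of unity $(f_x)_{x\in\Gamma}$ on $Y$ and constants $C,M>0$ such that the form $\omega$ on $Y$ defined by \eqref{eq omega} satisfies $|\omega_v|\leq Ce^{M\rho(v)}$ for all $v\in Y_\gamma$.
\end{lemma}
\begin{proof}
Let $w\colon\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. Let $\tilde\rho(v)$ be the average of $\rho$ with respect to the weight $w(d(v,\cdot))$. Then $\tilde\rho$ is smooth and $\Gamma$-invariant, and $|\tilde\rho-\rho|\leq1$. Its gradient is bounded, by volume comparison. The functions
\[
\tilde f_x(v):=w\bigl(d(v,xo)-\tilde\rho(v)-1\bigr)
\]
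are smooth, have uniformly bounded gradients, and satisfy $\sum_x\tilde f_x\geq1$. Set $f_x:=\tilde f_x/\sum_{x'}\tilde f_{x'}$.

Only those $x$ with $d(v,xo)\leq\rho(v)+3$ contribute at $v$. There are at most $Ce^{2h\rho(v)}$ of these, so $\sum_x|df_x|\leq Ce^{2h\rho(v)}$ at $v$. If $v\in Y_\gamma$, then a tuple of $k+1$ such elements has length at most $(k+1)(2\rho(v)+8)$. This proves the claim if $\tau_c$ has at most exponential growth. If $\Gamma\backslash Y$ is compact, then $\rho$ is bounded. Since there are only finitely many $Z$-orbits of tuples of bounded length, $\omega$ is then bounded on $Y_\gamma$.
\end{proof}

\subsection{Fourier coefficients of loops}

For $g\in\Gamma$, let $\xi_g$ be the gradient of the function $\frac12d(\cdot,go)^2$, so that $\xi_g(v)=-\exp_v^{-1}(go)$. By the Rauch and Hessian comparison theorems,
\begin{equation}\label{eq xi}
\begin{gathered}
|\xi_g(v)|=d(v,go),\qquad|\xi_g(v)-\xi_{g'}(v)|\leq d(go,g'o),\\
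1\leq(\nabla\xi_g)_v\leq1+\kappa\,d(v,go).
\end{gathered}
\end{equation}

We use the simplex
\[
\Delta^m=\{0=\theta_0\leq\theta_1\leq\cdots\leq\theta_m\leq\theta_{m+1}=1\},
\]
oriented by $(-1)^md\theta_1\wedge\cdots\wedge d\theta_m$. This is the standard orientation for the barycentric coordinates $\theta_{i+1}-\theta_i$. Set $\theta_{i+m+1}:=\theta_i+1$. For $x\in\Gamma^{m+1}$ and $\theta\in\Delta^m$, define $p\colon\R\to\Gamma$ by $p(t):=x_i$ if $\theta_i\leq t<\theta_{i+1}$. Then $p(t+1)=\gamma p(t)$, so $p$ has period $r$.

For $N\geq1$, consider the vector bundle
\[
\cE_N:=TY\oplus(TY\otimes\C)^N\to Y,
\]
whose elements we write as $(v;y_0,\ldots,y_N)$. Let $Q_N:=\sum_{j=1}^N|y_j|^2$. Define the smooth map $\sigma_x\colon Y\times\Delta^m\to\cE_N$ by $\sigma_x(v,\theta):=(v;y_0,\ldots,y_N)$, where
\begin{equation}\label{eq modes}
y_j=\frac1r\int_0^re^{-2\pi ijt/r}\,\xi_{p(t)}(v)\,dt.
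\end{equation}

\begin{lemma}\label{lem support}
Let $\sigma_x(v,\theta)=(v;y_0,\ldots,y_N)$. If $|y_0|\leq1$, then $v\in Y_\gamma$ and $d(v,x_0o)\leq1+rL(x)$. If also $Q_N\leq1$, then
\[
\min_{0\leq i\leq m}d(v,x_io)\leq2r+2+\frac{rL(x)}N.
\]
\end{lemma}
\begin{proof}
The vector $y_0$ is the gradient at $v$ of a $\gamma$-invariant function with Hessian at least $1$. This function has a unique minimum $v_0$, which is fixed by $\gamma$, and $d(v,v_0)\leq|y_0|$. So $|y_0|\leq1$ implies that $v\in Y_\gamma$.

Define $u\colon\R/\Z\to T_vY$ by $u(t):=\xi_{p(rt)}(v)$. Its Fourier coefficients are the vectors $y_j$ and their conjugates. By \eqref{eq xi}, its total variation is at most $rL(x)$, and $|y_0-\xi_{x_0}(v)|\leq rL(x)$. The last inequality gives the bound on $d(v,x_0o)$.

Let $J$ be the Fej\'er--Korovkin kernel, the multiple of
\[
\Bigl|\sum_{j=0}^N\sin\Bigl(\frac{\pi(j+1)}{N+2}\Bigr)e^{2\pi ijt}\Bigr|^2
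\]
with integral $1$. It is a nonnegative trigonometric polynomial of degree $N$, with first Fourier coefficient $\cos(\pi/(N+2))$. Because $8t^2\leq1-\cos(2\pi t)$ for $|t|\leq1/2$,
\[
\Bigl(\int_{-1/2}^{1/2}|t|J(t)\,dt\Bigr)^2\leq\int_{-1/2}^{1/2}t^2J(t)\,dt\leq\frac{1-\cos(\pi/(N+2))}8\leq\frac1{N^2}.
\]
We have $\|u(\cdot+t)-u\|_{L^1}\leq|t|rL(x)$, and hence $\|u-J*u\|_{L^1}\leq rL(x)/N$. Parseval's identity gives
\[
\|J*u\|_{L^1}^2\leq|y_0|^2+2Q_N\leq3.
\]
So $|u(t)|\leq2+rL(x)/N$ for some $t$. This means that $d(v,\gamma^ax_io)\leq2+rL(x)/N$ for some $0\leq i\leq m$ and $0\leq a<r$. Finally, $d(v,\gamma^av)\leq2r$.
\end{proof}

\subsection{A chain map}

Let $s\in\R$ act on $\cE_N$ by the rotation $y_j\mapsto e^{2\pi ijs/r}y_j$. Let $\iota$ be contraction with the vector field generating this action, and set $\deq:=d+\iota$. Let $\Omega_N$ be the space of differential forms on $\cE_N$ that are invariant under $Z$ and under rotations, and are supported where $|y_0|\leq1$. For $\alpha\in\Omega_N$ and $x\in\Gamma^{m+1}$, define
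\[
I(\alpha)(x):=\int_{Y\times\Delta^m}\sigma_x^*\alpha.
\]
The integrand has compact support by Lemma \ref{lem support}.

\begin{lemma}\label{lem chain}
The components of $I(\alpha)$ are normalised, $Z$-invariant cochains, and they vanish in degrees larger than $n(2N+1)$. Furthermore,
\[
I(\deq\alpha)=(b+B)I(\alpha).
\]
\end{lemma}
\begin{proof}
Invariance follows from the equality $\sigma_{zx}(zv,\theta)=z\sigma_x(v,\theta)$ for $z\in Z$. If $x_i=x_{i+1}$ with $0\leq i<m$, then $\sigma_x$ does not depend on $\theta_{i+1}$, so $I(\alpha)(x)=0$. The bound on the degree holds because $\dim\cE_N=n+n(2N+1)$.

On the $i$th face of $\Delta^m$, the map $\sigma_x$ equals the map associated to the tuple with $x_i$ deleted. Since $n$ is even, Stokes' theorem gives $I(d\alpha)=bI(\alpha)$.

Define $\Psi\colon Y\times[0,1]\times\Delta^m\to\cE_N$ by letting $\Psi(v,s,\theta)$ be $\sigma_x(v,\theta)$ rotated by $s$. Rotation invariance implies that $\Psi^*\alpha=\sigma_x^*\alpha+ds\wedge\sigma_x^*(\iota\alpha)$, so the integral of $\Psi^*\alpha$ is $I(\iota\alpha)(x)$. Rotating by $s$ amounts to replacing $p$ by $p(\cdot+s)$ in \eqref{eq modes}. So for $1\leq i\leq m+1$, on the region where $\theta_{i-1}\leq s\leq\theta_i$,
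\[
\Psi(v,s,\theta)=\sigma_{(x_{i-1},\ldots,x_{i+m})}(v,\theta'),\qquad\theta':=(\theta_i-s,\ldots,\theta_{i+m}-s).
\]
The map $(s,\theta)\mapsto\theta'$ is an affine bijection from this region onto $\Delta^{m+1}$, and
\[
(-1)^{m+1}d\theta'_1\wedge\cdots\wedge d\theta'_{m+1}=(-1)^{mi}\,ds\wedge(-1)^md\theta_1\wedge\cdots\wedge d\theta_m.
\]
Summing over $i$ and comparing with \eqref{eq B}, we find that $I(\iota\alpha)=BI(\alpha)$.
\end{proof}

\subsection{The cocycles}

We view $y_0,\ldots,y_N$ as tautological sections over $\cE_N$. Let $\nabla$ be the pullback of the Levi-Civita connection, and $R^Y$ its curvature. We call a form on $\cE_N$ \emph{universal} if it has the following description, the same in every oriented orthonormal frame at every point of $Y$. It is a polynomial in the components of $R^Y$, $\nabla y_j$ and $\nabla\bar y_j$, whose coefficients are smooth functions of $(y_0,\ldots,y_N)$ with all derivatives of polynomial growth. Universal forms are $\Gamma$-invariant, and products of universal forms are universal.

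Let $U$ be the Mathai--Quillen Thom form of $TY$, in the version supported where $|y_0|\leq1$; see \cite{MQ} or \cite[Section 1.6]{BGV}. It is a closed, universal $n$-form with integral $1$ over every fibre. We pull $U$ and $\omega$ back to $\cE_N$. Consider the rotation-invariant one-form
\[
\lambda_N:=\sum_{j=1}^N\frac r{2\pi j}\Imag\langle\nabla y_j,y_j\rangle,
\]
where the inner product is linear in its first entry. Then $\iota\lambda_N=Q_N$, and hence $\iota\,d\lambda_N=-dQ_N$. So for every $F\in C^\infty(\R)$, the finite sum
\[
F(\deq\lambda_N):=\sum_{q\geq0}\frac{F^{(q)}(Q_N)}{q!}(d\lambda_N)^q
\]
is $\deq$-closed. It depends multiplicatively on $F$. Choose $\psi\in C_c^\infty(-1,1)$ with $\psi(0)=1$, and let $\psi_1(t):=(1-\psi(t))/t$. Set
\[
\Theta_N:=\psi(\deq\lambda_N),\qquad\beta_N:=\lambda_N\wedge\psi_1(\deq\lambda_N).
\]
These forms are universal, because $d\langle\nabla y_j,y_j\rangle=\langle R^Yy_j,y_j\rangle-\langle\nabla y_j,\nabla y_j\rangle$. The form $\Theta_N$ is supported where $Q_N\leq1$, and
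\begin{equation}\label{eq exact}
1-\Theta_N=\deq\beta_N.
\end{equation}
Our higher orbital integrals are the cochains
\begin{equation}\label{eq def}
\Phi_{c,N}:=I(U\wedge\Theta_N\wedge\omega).
\end{equation}

\begin{proposition}\label{prop class}
The cochain $\Phi_{c,N}$ is a $(b,B)$-cocycle on $\C\Gamma$, with the same periodic class as $\tau_c$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem chain} and \eqref{eq exact}, $\Phi_{c,N}$ is a cocycle cohomologous to $I(U\wedge\omega)$. The latter has a single component, of degree $k$.

Consider the form
\[
W:=\sum_{x_0,\ldots,x_k\in\Gamma}c(x_0,\ldots,x_k)\,\mu(x_0)\,d\mu(x_1)\wedge\cdots\wedge d\mu(x_k)
\]
on the simplex of finitely supported probability measures $\mu$ on $\Gamma$. It is closed, by the cocycle identity and the relations $\sum_g\mu(g)=1$ and $\sum_gd\mu(g)=0$. The form $\omega$ is its pullback along the map $f\colon v\mapsto(f_g(v))_{g\in\Gamma}$.

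For $x\in\Gamma^{m+1}$ and $\theta\in\Delta^m$, let $\mu_x(\theta)$ be the distribution of $p(t)$, for $t$ uniform in $[0,r]$. Because $c$ is alternating and $\gamma$-invariant in each variable, we have $\int_{\Delta^k}\mu_x^*W=c(x)$ if $m=k$. For fixed $\theta$, the vector field $v\mapsto y_0$ has a single zero, which is nondegenerate of index $1$, and its norm tends to infinity. So $\sigma_x^*U$ has integral $1$ over $Y\times\{\theta\}$, and
\[
I(U\wedge\omega)(x)-c(x)=\int_{Y\times\Delta^k}\sigma_x^*U\wedge(\omega-\mu_x^*W).
\]
If $k=0$, then $c$ is constant and this is zero.

If $k>0$, then the linear homotopy from $\mu_x(\theta)$ to $f(v)$ gives $(k-1)$-forms $\eta_x$ on $Y\times\Delta^m$ with $d\eta_x=\omega-\mu_x^*W$. These are compatible with faces and with the action by $Z$. For $x\in\Gamma^k$, set
\[
\vartheta(x):=\int_{Y\times\Delta^{k-1}}\sigma_x^*U\wedge\eta_x.
\]
By Stokes' theorem, $I(U\wedge\omega)-\tau_c=b\vartheta$. The integrand defining $\vartheta(x)$ is a pullback along the map $(v,\theta)\mapsto(v,\mu_x(\theta))$. If two entries of $x$ lie in the same orbit of $\gamma$, then this map has rank less than $n+k-1$, so $\vartheta(x)=0$. Hence $\vartheta$ is normalised, and $B\vartheta=0$ by \eqref{eq B}.
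\end{proof}

\section{Continuity of the cocycles}\label{sec cont}

The following estimate is the key step in the proof of Theorem \ref{thm ext}. The constants $h$ and $M$ are those in \eqref{eq growth} and Lemma \ref{lem omega}.

\begin{proposition}\label{prop estimate}
Let $1\leq N\leq N'$. Let $\alpha\in\Omega_{N'}$ be a universal form supported where $Q_N\leq1$. For every $m$, there are $C,l>0$ such that for all $a_i\in\C\Gamma_{R_i}$, with $L:=R_0+\cdots+R_m$,
\begin{equation}\label{eq estimate}
|I(\alpha\wedge\omega)(a_0,\ldots,a_m)|\leq C(1+L)^l\,e^{r(M+3h)L/N}\prod_{i=0}^m\|a_i\|.
\end{equation}
\end{proposition}
\begin{proof}
In this proof, $C$ and $l$ denote constants that may change from line to line. They do not depend on $v$, $\theta$, $R_i$ or $a_i$.

\emph{Step 1: unfolding.} Let $A(v,\theta,x)$ be the density of the top degree part of $\sigma_x^*(\alpha\wedge\omega)$ on $Y\times\Delta^m$, and let $P(x):=\prod_ia_i(x_{i-1}^{-1}x_i)$. Both are $Z$-invariant. Let $\chi\geq0$ be a function on $Y$ whose translates by $Z$ add up to $1$. By \eqref{eq cochain},
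\begin{equation}\label{eq unfold}
I(\alpha\wedge\omega)(a_0,\ldots,a_m)=\int_Y\int_{\Delta^m}\chi(v)S(v,\theta)\,d\theta\,dv,
\end{equation}
where
\[
S(v,\theta):=\sum_{x\in\Gamma^{m+1}}A(v,\theta,x)P(x).
\]
We estimate $S(v,\theta)$ for fixed $v$ and $\theta$.

\emph{Step 2: the support of the sum.} Set $T:=2r+2+rL/N$, and
\[
B_0:=\{g\in\Gamma;\ d(v,go)\leq T\},\qquad B_1:=\{g\in\Gamma;\ d(v,go)\leq T+L\}.
\]
Suppose that $A(v,\theta,x)P(x)\neq0$. Then $L(x)\leq L$. By Lemma \ref{lem support}, $v\in Y_\gamma$ and some $x_j$ lies in $B_0$. Hence $\rho(v)\leq T$, and $x_0,\ldots,x_m\in B_1$. So we may assume that $v\in Y_\gamma$ and $|\omega_v|\leq Ce^{MT}$, and restrict the sum to the disjoint union of the product sets
\[
\Pi_j:=(B_1\setminus B_0)^j\times B_0\times B_1^{m-j},\qquad0\leq j\leq m.
\]

\emph{Step 3: separation of variables.} By \eqref{eq modes},
\[
y_j=\sum_{i=0}^m\sum_{a=0}^{r-1}w_{ija}(\theta)\,\xi_{\gamma^ax_i}(v),
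\]
for smooth functions $w_{ija}$ on $\Delta^m$ that do not depend on $x$ or $v$. Therefore
\[
\sigma_x^*(\nabla y_j)=\sum_{i,a}\bigl(dw_{ija}\otimes\xi_{\gamma^ax_i}+w_{ija}\nabla\xi_{\gamma^ax_i}\bigr).
\]
Every term in these two sums depends on only one of the $x_i$. Choose an oriented orthonormal frame at $v$, and expand the polynomial that defines $\alpha$. This expresses $A(v,\theta,x)$ as a sum of at most $C$ terms of the form
\begin{equation}\label{eq term}
\nu\,F\bigl(\zeta_0(x_0)+\cdots+\zeta_m(x_m)\bigr)\prod_{i=0}^mF_i(x_i).
\end{equation}
Here $F$ is one of the finitely many coefficient functions of $\alpha$, defined on $V:=\R^n\oplus\C^{nN'}$. The functions $\zeta_i\colon\Gamma\to V$ and $F_i\colon\Gamma\to\C$ and the number $\nu$ depend on $v$ and $\theta$. The curvature tensor is bounded, so $|\nu|\leq C|\omega_v|\leq Ce^{MT}$. By \eqref{eq xi} and the inequality $d(v,\gamma^av)\leq2r$, we have
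\[
|\zeta_i|\leq C(1+L),\qquad|F_i|\leq C(1+L)^l\qquad\text{on }B_1.
\]

On $\Pi_j$, the argument of $F$ lies in a ball of radius $C(1+L)$. Multiply $F$ by a dilate of a fixed cutoff function, equal to $1$ on this ball. The derivatives of $F$ have pol\-y\-no\-mi\-al growth, so the Fourier transform of the product has $L^1$-norm at most $C(1+L)^l$. By Fourier inversion, the expression \eqref{eq term} is, on $\Pi_j$, an integral over $\eta\in V^*$ of the products
\[
\prod_{i=0}^me^{\sqrt{-1}\,\eta(\zeta_i(x_i))}F_i(x_i),
\]
with respect to a measure of total variation at most $C(1+L)^le^{MT}$.

\emph{Step 4: a trace.} Absorbing the indicator function of $\Pi_j$ into these products, we are left with sums
\[
\sum_{x\in\Gamma^{m+1}}P(x)\prod_{i=0}^mG_i(x_i),
\]
where $\|G_i\|_\infty\leq C(1+L)^l$ for all $i$, and $G_j$ is supported in $B_0$. Let $a_i$ act on $\ell^2(\Gamma)$ through the kernel $(g,g')\mapsto a_i(g^{-1}g')$. This operator has norm $\|a_i\|$. Let $G_i$ act by multiplication, and $\gamma$ by left translation. Since $x_{-1}=\gamma^{-1}x_m$, the above sum equals
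\[
\Tr(\gamma\,a_0G_0\,a_1G_1\cdots a_mG_m).
\]
The rank of $G_j$ is at most $\#B_0$. It follows that
\begin{equation}\label{eq S}
|S(v,\theta)|\leq C(1+L)^le^{MT}\,1_{Y_\gamma}(v)\,\#B_0\prod_{i=0}^m\|a_i\|.
\end{equation}

\emph{Step 5: integration over $v$.} By the definition of $\chi$,
\[
\int_{Y_\gamma}\chi(v)\,\#B_0\,dv=\sum_{g\in Z\backslash\Gamma}\vol\bigl(Y_\gamma\cap B(go,T)\bigr).
\]
If the term for $g$ is nonzero, then $|g^{-1}\gamma g|\leq2T+2$. The map $g\mapsto g^{-1}\gamma g$ is injective on $Z\backslash\Gamma$, so by \eqref{eq growth} the sum is at most $Ce^{3hT}$. Together with \eqref{eq unfold} and \eqref{eq S}, this proves \eqref{eq estimate}.
\end{proof}

\begin{corollary}\label{cor cont}
In the setting of Proposition \ref{prop estimate}, suppose that $N>r(M+3h)/\delta$. Then all components of $I(\alpha\wedge\omega)$ extend continuously to $\cA_\delta$.
\end{corollary}
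\begin{proof}
The right hand side of \eqref{eq estimate} is now at most $C\prod_ie^{\delta R_i}\|a_i\|$. So we obtain a bounded multilinear form by summing over decompositions $a=\sum_Ra_R$ of the arguments. It remains to show that the result does not depend on the decompositions. If $\sum_Ra_R=0$, then the partial sum $s_R:=a_0+\cdots+a_R$ lies in $\C\Gamma_R$, and
\[
e^{\delta R}\|s_R\|\leq\sum_{R'>R}e^{\delta R'}\|a_{R'}\|\to0
\]
as $R\to\infty$. Applying the estimate with $s_R$ as one of the arguments, we see that such a decomposition contributes zero.
\end{proof}

\section{Proofs of the main results}

\subsection{Proofs of Theorems \ref{thm ext} and \ref{thm index}}

\begin{proof}[Proof of Theorem \ref{thm ext}]
Let $c_1,\ldots,c_p$ be the $\gamma$-cocycles given by Lemma \ref{lem Burghelea}. Choose $M$ so that Lemma \ref{lem omega} holds for all of them. Let $N$ be the smallest integer larger than $r(M+3h)/\delta$. By Corollary \ref{cor cont} and Proposition \ref{prop class}, the sum $\sum_i\Phi_{c_i,N}$ extends to a continuous $(b,B)$-cocycle on $\cA_\delta$, whose restriction to $\C\Gamma$ has the periodic class of $\varphi$. Its components have degrees at most $n(2N+1)$.

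The continuous cochains on $\cA_\delta$ supported on the conjugacy class of $\gamma$ form a cocyclic vector space. In any cocyclic vector space over $\C$, a $(b,B)$-cocycle with components in degrees $m,m-2,\ldots$ is cohomologous to a cyclic cocycle of degree $m$; see \cite[Sections 2.1 and 2.5]{Loday}. Applied to $\sum_i\Phi_{c_i,N}$, this gives a cyclic cocycle $\Phi_\delta$ with properties (a) and (b).

For (c), let $N'\geq N$ be the integer associated to $\delta'$. By \eqref{eq exact}, we have on $\cE_{N'}$,
\[
\Theta_N-\Theta_{N'}=\Theta_N(1-\Theta_{N'})-\Theta_{N'}(1-\Theta_N)=\deq(\Theta_N\beta_{N'}-\Theta_{N'}\beta_N).
\]
Hence, for each $c=c_i$,
\[
\Phi_{c,N}-\Phi_{c,N'}=(b+B)\,I\bigl(U\wedge(\Theta_N\beta_{N'}-\Theta_{N'}\beta_N)\wedge\omega\bigr).
\]
Since $Q_N\leq Q_{N'}$, the universal form $U\wedge(\Theta_N\beta_{N'}-\Theta_{N'}\beta_N)$ is supported where $Q_N\leq1$. So the primitive on the right is continuous on $\cA_\delta$, by Corollary \ref{cor cont}.
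\end{proof}

\begin{lemma}\label{lem hol}
The algebra $\bigcup_{\delta>0}\cA_\delta$ and its matrix algebras are closed under holomorphic functional calculus. Consequently, \eqref{eq K} holds.
\end{lemma}
\begin{proof}
Let $a=\sum_Ra_R\in\cA_\delta$, and let $\varepsilon>0$. Choose $R_0$ such that $\sum_{R>R_0}e^{\delta R}\|a_R\|<\varepsilon$. Grouping the terms with $R\leq R_0$, we find that for $\delta'\leq\delta$,
\[
\|a\|_{\delta'}\leq e^{\delta'R_0}(\|a\|+\varepsilon)+\varepsilon.
\]
So $\|a\|_{\delta'}\to\|a\|$ as $\delta'\downarrow0$.

If $a$ is invertible in $C^*_r(\Gamma)$, choose $a'\in\C\Gamma$ with $\|1-aa'\|<1$ and $\|1-a'a\|<1$. These inequalities then hold in $\cA_{\delta'}$ for small $\delta'$, so $a$ is invertible there. Thus the resolvent sets of any element in the algebras $\cA_{\delta'}$ form an increasing open cover of its resolvent set in $C^*_r(\Gamma)$, and every compact contour lies in one of them. The same argument applies to matrices. Now \eqref{eq K} follows from the density theorem \cite[Chapter III, Appendix C]{Connes} and the fact that $K_0$ commutes with increasing unions.
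\end{proof}

\begin{proof}[Proof of Theorem \ref{thm index}]
The cocycle $\Phi_\delta\#\Tr$ extends to the projective tensor product $\cA_\delta\hat\otimes\cL^1$. The union of the matrix algebras over $\cA_\delta$ is dense in this Banach algebra, so it has the same $K$-theory as $\cA_\delta$. Under this identification, $\ind^{\mathrm{alg}}(D)$ defines a class in $K_0(\cA_\delta)$ that maps to $\ind_\Gamma(D)$. Hence
\[
\langle\Phi,\ind_\Gamma(D)\rangle=\langle\Phi_\delta\#\Tr,\ind^{\mathrm{alg}}(D)\rangle=\langle\varphi\#\Tr,\ind^{\mathrm{alg}}(D)\rangle,
\]
where the second equality follows from Theorem \ref{thm ext}(b). Combining this with \eqref{eq alg index} gives \eqref{eq index}.
\end{proof}

\subsection{Proof of Theorem \ref{thm sharp}}

Exponential distortion in $\Z^2\rtimes_A\Z$ is a known obstruction to polynomial bounds on group cocycles; see \cite{JOR}. The argument below applies it to cyclic cocycles of all degrees.

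The entries of a matrix $g\in\Gamma$ are at most $Ce^{C|g|}$, so $\tau_c$ has at most exponential growth. Let $u\in\Gamma$ be translation by the first basis vector $e_1$, and let $t\in\Gamma$ be the linear map $A$. For $j\geq1$, define the homomorphism
\[
\phi_j\colon\Z^2\to\Gamma,\qquad\phi_j(p,q):=u^pt^ju^qt^{-j}.
\]
Let $c_0$ be the area cocycle on $\Z^2$. Then $\phi_j^*\tau_c=d_j\tau_{c_0}$, where
\[
d_j:=\det(e_1,A^je_1)\geq2^{j-1}.
\]
The cocycle $\tau_{c_0}$ is a nonzero multiple of the fundamental class of the dual torus. So there is a periodic cycle $(\zeta_0,\zeta_2,\ldots)$ over $\C[\Z^2]$ whose pairing with $\tau_{c_0}$ equals $1$.

Let $\Phi$ be a continuous cyclic cocycle of degree $m$, on $\cA_\delta$ or on $\cB$, that restricts to the periodic class of $\tau_c$. Then
\[
\Phi\bigl((\phi_j)_*\zeta_m\bigr)=d_j.
\]
The chain $\zeta_m$ is a fixed, finite linear combination of tuples of elements of $\Z^2$. So there is a continuous $(2m+2)$-linear form $\Upsilon$ on the algebra in question, independent of $j$, such that
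\begin{equation}\label{eq dj}
d_j=\Upsilon(t^j,t^{-j},\ldots,t^j,t^{-j}).
\end{equation}
In $\cA_\delta$, we have $\|t^{\pm j}\|_\delta\leq e^{\delta(j|t|+1)}$. So \eqref{eq dj} implies that $\log2\leq(2m+2)\delta|t|$. This proves (a).

The invertible elements of $\cB$ form an open set, so inversion is continuous in this Fr\'echet algebra. Hence the maps $z\mapsto(1-zt^{\pm1})^{-1}$ are holomorphic from the open unit disc to $\cB$. Their Taylor coefficients are the powers $t^{\pm j}$. By the Cauchy estimates, every continuous seminorm of $t^{\pm j}$ grows subexponentially in $j$. This contradicts \eqref{eq dj}, and (b) follows. \qed

\section{Applications and special cases}

\subsection{Higher eta invariants}

Let $X$ be an odd-dimensional Riemannian manifold on which $\Gamma$ acts freely, properly, cocompactly and isometrically. Let $D$ be an equivariant, self-adjoint Dirac operator on a bundle $E\to X$. Suppose that $\spec(D)$ does not meet $(-\varsigma,\varsigma)$, for some $\varsigma>0$. An example is the $\mathrm{Spin}$-Dirac operator for an invariant metric of positive scalar curvature.

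Choose a relatively compact fundamental domain $\cF\subset X$, and let $\cH:=L^2(E|_\cF)$. We identify $L^2(E)$ with $\ell^2(\Gamma)\otimes\cH$, and write $\cB_\delta:=\cA_\delta\hat\otimes\cL^1(\cH)$. For $s>0$, set
\[
u_s:=e^{2\pi iF(sD)},\qquad\text{where }F(\lambda):=\frac1{\sqrt\pi}\int_{-\infty}^\lambda e^{-y^2}\,dy.
\]
Let $\varphi$ be as in Theorem \ref{thm ext}, of even degree, with $\gamma\neq e$. Let $2l$ be the degree of $\Phi_\delta$. Up to normalisation, the higher delocalised eta invariant of \cite{CWXY} associated to $\Phi_\delta$ is
\begin{equation}\label{eq eta}
\int_0^\infty(\Phi_\delta\#\Tr)\Bigl(\dot u_su_s^{-1}\otimes\bigl((u_s-1)\otimes(u_s^{-1}-1)\bigr)^{\otimes l}\Bigr)\,ds.
\end{equation}

\begin{theorem}\label{thm eta}
There is a constant $C_X>0$, depending only on the actions on $X$ and $Y$, such that \eqref{eq eta} converges absolutely if $\delta<\varsigma/C_X$.
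\end{theorem}

Fix an integer $q>\dim(X)/2$. For a Schwartz function $g$ on $\R$, write
\[
\|g\|_D:=\sup_{\lambda\in\spec(D)}(1+\lambda^2)^{2q}|g(\lambda)|.
\]

\begin{lemma}\label{lem calculus}
There are a constant $C_1$ and, for every $\delta>0$, a constant $C$, with the following property. If $\supp\hat g\subset[-R,R]$, then
\[
\|g(D)\|_{\cB_\delta}\leq Ce^{\delta C_1R}\|g\|_D.
\]
\end{lemma}
\begin{proof}
By the choice of $q$ and elliptic regularity, the operator
\[
\varrho:=1_\cF(1+D^2)^{-q}\colon L^2(E)\to\cH
\]
is of trace class. Let $f\in C_c^\infty(X)$ be equal to $1$ on $\cF$. Define $J\colon L^2(E)\to\ell^2(\Gamma)\otimes L^2(E)$ by
\[
(Jw)(x):=(1+D^2)^q\,f\,x^{-1}(1+D^2)^{-q}w.
\]
It is bounded, by elliptic estimates and local finiteness of the translates of $\supp f$. The identification $L^2(E)\cong\ell^2(\Gamma)\otimes\cH$ equals $(1\otimes\varrho)J$. So
\[
g(D)=(1\otimes\varrho)\,T\,(1\otimes\varrho^*),\qquad T:=J(1+D^2)^{2q}g(D)J^*.
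\]
The operator $T$ is $\Gamma$-invariant, with norm at most $C\|g\|_D$. By finite propagation speed and cocompactness, its entry at $(x,x')$ vanishes unless $|x^{-1}x'|\leq C_1R+C$. Hence its matrix coefficients with respect to unit vectors in $L^2(E)$ are elements of $\C\Gamma$ whose norms in $\cA_\delta$ are at most $Ce^{\delta C_1R}\|g\|_D$. The claim follows when we insert the singular value decomposition of $\varrho$ on both sides of $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm eta}]
For an integer $R\geq0$, let $\varepsilon_R(g)$ be the distance, with respect to $\|\cdot\|_D$, from $g$ to the Schwartz functions whose Fourier transforms are supported in $[-R,R]$. Lemma \ref{lem calculus} and a telescoping sum give
\begin{equation}\label{eq telescope}
\|g(D)\|_{\cB_\delta}\leq C\sum_{R=0}^\infty e^{\delta C_1R}\varepsilon_R(g).
\end{equation}
To estimate $\varepsilon_R(g)$, we multiply $\hat g$ by a cutoff function equal to $1$ on $[-R/2,R/2]$. We use the fact that $\|\cdot\|_D$ is bounded in terms of the $L^1$-norms of the Fourier transform and its first $4q$ derivatives.

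First let $s\geq1$. We have $\dot u_su_s^{-1}=2i\sqrt\pi\,g_s(D)$, where $g_s(\lambda):=\lambda e^{-s^2\lambda^2}$. Approximating $g_s$ either by zero or by a cutoff as above, we find that
\[
\varepsilon_R(g_s)\leq C\min\bigl(e^{-\varsigma^2s^2/2},e^{-R^2/(64s^2)}\bigr)\leq Ce^{-\varsigma^2s^2/8}e^{-\varsigma R/16}.
\]
Here we bounded the minimum by the geometric mean, and used the inequality $\varsigma^2s^2/8+R^2/(128s^2)\geq\varsigma R/16$. Take $C_X:=16C_1$. Then \eqref{eq telescope} gives
\[
\|g_s(D)\|_{\cB_\delta}\leq Ce^{-\varsigma^2s^2/8}.
\]
Since $F(s\lambda)$ tends to an integer as $s\to\infty$, for every $\lambda\in\spec(D)$,
\[
u_s=\exp\Bigl(-2i\sqrt\pi\int_s^\infty g_{s'}(D)\,ds'\Bigr).
\]
So $u_s^{\pm1}-1$ is bounded in $\cB_\delta$ for $s\geq1$, and \eqref{eq eta} converges at infinity.

Now let $s\leq1$. Up to a factor $2i\sqrt\pi/s$, every argument in \eqref{eq eta} is of the form $g(sD)$, where $g(\lambda)$ is $\lambda e^{-\lambda^2}$ or $e^{\pm2\pi iF(\lambda)}-1$. These functions are entire, and rapidly decreasing on every horizontal strip. So $\hat g$ and its derivatives decay faster than any exponential function.

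The action is free and cocompact, so there is an $\varepsilon>0$ such that every nontrivial element of $\Gamma$ moves every point of $X$ by more than $(2l+2)\varepsilon$. Cut off the Fourier transform of $g(s\,\cdot)$ to $[-\varepsilon,\varepsilon]$, and apply Lemma \ref{lem calculus} and \eqref{eq telescope}. This gives a decomposition $g(sD)=T_s+T'_s$, where $T_s$ has propagation at most $\varepsilon$, and
\[
\|T_s\|_{\cB_\delta}\leq Cs^{-4q},\qquad\|T'_s\|_{\cB_\delta}\leq Ce^{-1/s}.
\]
The cocycle $\Phi_\delta\#\Tr$ vanishes if all its $2l+1$ arguments have propagation at most $\varepsilon$, because $\Phi_\delta$ is supported on the conjugacy class of $\gamma\neq e$. So the integrand in \eqref{eq eta} is bounded by a power of $1/s$ times $e^{-1/s}$, and the integral converges at zero.
\end{proof}

\subsection{Lattices}

Theorem \ref{thm ext} applies to the orbital integral at every element of finite order in every discrete subgroup of $G$, because these cocycles are bounded.

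If $\Gamma$ is an arithmetic lattice in a semisimple group, such as $\SL(d,\Z)$, then it also applies to every class in $H^*(\Gamma;\C)$. Indeed, Borel \cite[Theorem 7.4]{Borel} showed that every such class is represented by a closed, $\Gamma$-invariant form of moderate growth on $G/K$. Integrating this form over geodesic simplices and antisymmetrising gives a cocycle of at most exponential growth.

For cocompact lattices, there is no growth condition. We then obtain the analogue of the fact \cite{HST,ST} that higher orbital integrals separate the elements of $K_*(C^*_r(G))$.

\begin{corollary}\label{cor detect}
Let $\Gamma$ be a cocompact lattice in $G$, and let $y\in K_0(C^*_r(\Gamma))$. Suppose that $\langle\Phi,y\rangle=0$ for the cocycles $\Phi$ associated to all $\gamma$-cocycles of even degree, for all $\gamma\in\Gamma$ of finite order. Then $y$ is a torsion element.
\end{corollary}
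\begin{proof}
Ma, Tiwari and Yu \cite[Theorem 6.1]{MTY} proved that the assembly map $K_0^\Gamma(G/K)\to K_0(C^*_r(\Gamma))$ is an isomorphism. By \cite{BHS}, the preimage of $y$ is represented by a twisted $\mathrm{Spin}^c$-Dirac operator $D$ on a proper, cocompact $\Gamma$-manifold. By \eqref{eq index}, all integrals $\int_{X^\gamma}\chi_\gamma\,\omega_c\wedge\AS_\gamma(D)$ vanish. These are the components of the Baum--Connes Chern character of the class of $D$, and this character is rationally injective \cite{BC}.
\end{proof}

If $\varphi$ is the canonical trace, then it already pairs with $K_0(C^*_r(\Gamma))$. By Theorem \ref{thm index}, that pairing agrees with $\langle\Phi,-\rangle$ on indices. We have not been able to decide whether they agree on all of $K_0(C^*_r(\Gamma))$ for every discrete subgroup $\Gamma<G$. The primitive $\beta_N$ in \eqref{eq exact} is not supported where $Q_N\leq1$, so Proposition \ref{prop estimate} does not apply to it.

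\section{Notation}

\begin{itemize}
\item Groups and spaces: $\Gamma$, $Y$, $o$, $n$, $h$ (start of Section 2); $\gamma$, $r$, $Z$ (Subsection 2.1); $Y_\gamma$, $\rho$, $M$ (Subsection 3.1).
\item Algebras: $\C\Gamma_R$, $\cA_\delta$ (Subsection 2.1); $\cB_\delta$ (Subsection 6.1).
\item Loops: $L(x)$ (Subsection 2.1); $\xi_g$, $\cE_N$, $y_j$, $Q_N$, $\sigma_x$ (Subsection 3.2).
\item Forms: $\omega$ (Lemma \ref{lem omega}); $\deq$, $\Omega_N$, $I$ (Subsection 3.3); $U$, $\lambda_N$, $\Theta_N$, $\beta_N$ (Subsection 3.4).
\item Cocycles: $c$, $\tau_c$, $\Phi_\delta$ (Subsection 2.1); $\Phi_{c,N}$ (see \eqref{eq def}).
\end{itemize}

\begin{thebibliography}{99}
\small

\bibitem{Atiyah} M.~F. Atiyah, Circular symmetry and stationary-phase approximation, \emph{Ast\'erisque} 131 (1985).

\bibitem{BC} P.~Baum and A.~Connes, Chern character for discrete groups, in: \emph{A f\^ete of topology}, Academic Press, 1988.

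\bibitem{BHS} P.~Baum, N.~Higson and T.~Schick, A geometric description of equivariant $K$-homology for proper actions, in: \emph{Quanta of maths}, Clay Math. Proc. 11, 2010.

\bibitem{BGV} N.~Berline, E.~Getzler and M.~Vergne, \emph{Heat kernels and Dirac operators}, Springer, 1992.

\bibitem{Borel} A.~Borel, Stable real cohomology of arithmetic groups II, in: \emph{Manifolds and Lie groups}, Progr. Math. 14, Birkh\"auser, 1981.

\bibitem{Burghelea} D.~Burghelea, The cyclic homology of the group rings, \emph{Comment. Math. Helv.} 60 (1985).

\bibitem{Chatterji} I.~Chatterji, Introduction to the rapid decay property, arXiv:1604.06387.

\bibitem{CWXY} X.~Chen, J.~Wang, Z.~Xie and G.~Yu, Delocalized eta invariants, cyclic cohomology and higher rho invariants, arXiv:1901.02378.

\bibitem{Connes} A.~Connes, \emph{Noncommutative geometry}, Academic Press, 1994.

\bibitem{CGM} A.~Connes, M.~Gromov and H.~Moscovici, Group cohomology with Lipschitz control and higher signatures, \emph{Geom. Funct. Anal.} 3 (1993).

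\bibitem{CM90} A.~Connes and H.~Moscovici, Cyclic cohomology, the Novikov conjecture and hyperbolic groups, \emph{Topology} 29 (1990).

\bibitem{Eckmann} B.~Eckmann, Cyclic homology of groups and the Bass conjecture, \emph{Comment. Math. Helv.} 61 (1986).

\bibitem{GJP} E.~Getzler, J.~D.~S. Jones and S.~Petrack, Differential forms on loop spaces and the cyclic bar complex, \emph{Topology} 30 (1991).

\bibitem{HST} P.~Hochs, Y.~Song and X.~Tang, An index theorem for higher orbital integrals, arXiv:2005.06119.

\bibitem{JOR} R.~Ji, C.~Ogle and B.~Ramsey, $\mathcal{B}$-bounded cohomology and applications, \emph{Internat. J. Algebra Comput.} 23 (2013).

\bibitem{John} S.~A.~K.~A. John, Secondary higher invariants and cyclic cohomology for groups of polynomial growth, arXiv:2007.12776.

\bibitem{Jones} J.~D.~S. Jones, Cyclic homology and equivariant homology, \emph{Invent. Math.} 87 (1987).

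\bibitem{Kasparov} G.~Kasparov, Equivariant $KK$-theory and the Novikov conjecture, \emph{Invent. Math.} 91 (1988).

\bibitem{Loday} J.-L. Loday, \emph{Cyclic homology}, second edition, Springer, 1998.

\bibitem{Lott} J.~Lott, Higher eta-invariants, \emph{$K$-Theory} 6 (1992).

\bibitem{MTY} Q.~Ma, S.~Tiwari and G.~Yu, Decay rate and the Baum--Connes conjecture for high rank cocompact lattices, arXiv:2612.24252.

\bibitem{MQ} V.~Mathai and D.~Quillen, Superconnections, Thom classes, and equivariant differential forms, \emph{Topology} 25 (1986).

\bibitem{Paradan} P.-E. Paradan, Formules de localisation en cohomologie \'equivariante, \emph{Compositio Math.} 117 (1999).

\bibitem{PPT} M.~Pflaum, H.~Posthuma and X.~Tang, Cyclic cocycles on deformation quantizations and higher index theorems, \emph{Adv. Math.} 223 (2010).

\bibitem{PP} P.~Piazza and H.~Posthuma, Higher genera for proper actions of Lie groups, \emph{Ann. $K$-Theory} 4 (2019).

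\bibitem{PPST} P.~Piazza, H.~Posthuma, Y.~Song and X.~Tang, Higher Lefschetz formulas on $\Gamma$-proper manifolds, preprint.

\bibitem{PSZ} P.~Piazza, T.~Schick and V.~F. Zenobi, Mapping analytic surgery to homology, higher rho numbers and metrics of positive scalar curvature, arXiv:1905.11861.

\bibitem{Pu10} M.~Puschnigg, New holomorphically closed subalgebras of $C^*$-algebras of hyperbolic groups, \emph{Geom. Funct. Anal.} 20 (2010).

\bibitem{Pu11} M.~Puschnigg, Finitely summable Fredholm modules over higher rank groups and lattices, \emph{J. $K$-Theory} 8 (2011).

\bibitem{ST} Y.~Song and X.~Tang, Higher orbit integrals, cyclic cocycles, and $K$-theory of reduced group $C^*$-algebra, arXiv:1910.00175.

\bibitem{WW} B.-L. Wang and H.~Wang, Localized index and $L^2$-Lefschetz fixed-point formula for orbifolds, \emph{J. Differential Geom.} 102 (2016).

\bibitem{XY} Z.~Xie and G.~Yu, Higher invariants in noncommutative geometry, arXiv:1905.12632.

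\end{thebibliography}

\end{document}
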